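\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Ex}{Example}
\newtheorem{Def}{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Sd}{\mathfrak{S}_d}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cdet}{\operatorname{cdet}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\PRF}{\noindent{\bf Proof.} }
\newcommand{\BX}{\hfill$\Box$\medskip}

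\title{Manin matrices and separation of variables\\ for quantum Gaudin and Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We separate the variables in the quantum Hitchin system of $GL_n$, for every $n$ and on a curve $X$ of any genus. Marked points are allowed, so the $gl_n$ Gaudin model is included. The result is an isomorphism of the skew field of quantum observables with the skew field of symmetric differential operators on $X^d$, where $d$ is the number of degrees of freedom. It quantizes the classical spectral transformation, and each of the $d$ canonical pairs satisfies the equation of Talalaev's quantum spectral curve.

This proves a conjecture of Enriquez and Rubtsov, and solves the separation problem that Chervov and Falqui left open for the Gaudin model with $n>2$. The isomorphism is a product of $n-1$ Fourier transforms. The separated equation comes from expanding the determinant of a Manin matrix along its last column.
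\end{abstract}

\tableofcontents

\section{Introduction and Summary of the Results}

Separation of variables, in the form given to it by Sklyanin \cite{Sk95}, asks for canonical pairs $(x_a,y_a)$ which are coordinates on the phase space and which all lie on the spectral curve. For the classical $GL_n$ systems of Gaudin and Hitchin type such pairs are well known \cite{AHH93,Hu96,GNR99}. Let $\varphi$ be a Higgs field on a bundle having a unique section $s$, up to a scalar. Then the $x_a$ are the zeros of
\[
s\wedge\varphi s\wedge\dots\wedge\varphi^{n-1}s ,
\]
and $y_a$ is the eigenvalue of $\varphi(x_a)$ on the quotient of the fibre by the span of these vectors. This birational map is called the {\em spectral transformation}.

In the quantum theory the spectral curve is Talalaev's operator $\det(\partial_z-L(z))$ \cite{Ta04}. Chervov and Falqui \cite{CF07} noticed that $\partial_z-L(z)$ is a Manin matrix, so that much of linear algebra applies to it. They conjectured a recipe for quantum separated variables in the Yangian case, and posed the Gaudin case with $n>2$ as an open problem. Earlier, Enriquez and Rubtsov \cite{ER05} had conjectured that the spectral transformation of the Hitchin system can be quantized, and had checked this for rank $2$ on a rational curve. We construct the quantization for every rank and genus.

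Let $X$ be a smooth projective complex curve of genus $g$, let $\Sigma$ be an effective divisor on it (possibly zero), and put $\Omega=K_X(\Sigma)$.

\begin{Def}
A {\em flagged bundle} is a vector bundle $\cE$ on $X$ with a complete flag of subbundles in $\cE|_\Sigma$.
\end{Def}

Let $\cB$ be the stack of flagged bundles of rank $n\ge2$ and of a fixed degree. We assume that one of the following holds:
\begin{itemize}
\item $g\ge2$ and $\chi(\cE)\equiv1 \bmod n$;
\item $\deg\Omega>0$ and $\Sigma$ has a point of multiplicity one.
\end{itemize}
The generic flagged bundles are then parametrized by a variety $B$ of dimension
\[
d=n^2(g-1)+1+\tfrac12n(n-1)\deg\Sigma .
\]
We exclude the trivial case $d=0$.

The quantum observables are the differential operators on $B$ at the critical level, with arbitrary weights at $\Sigma$. Let $\DD$ be their skew field of fractions. Fix an affine open set $X^\circ\subset X\setminus\Sigma$ with an \'etale coordinate $z$. Talalaev's formula (Section \ref{s-tal}) defines the quantum spectral curve
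\[
\cQ=\sum_{k=0}^nQH_k(z)\,\partial_z^k,\qquad QH_k(z)\in\mathcal O(X^\circ)\otimes\DD ,
\]
whose coefficients are the quantum Hitchin Hamiltonians. Let $\EE$ be the skew field of fractions of the differential operators on $X^d$. It is generated by the functions of $d$ points $x_a\in X$ and by $y_a=\partial/\partial z(x_a)$, and the symmetric group $\Sd$ acts on it.

\begin{Th}\label{main}
There is an isomorphism of skew fields $\sigma:\DD\to\EE^{\Sd}$ with the following properties.
\begin{enumerate}
\item For $a=1,\dots,d$,
\begin{equation}\label{sep}
\sum_{k=0}^n(-y_a)^k\,QH^\sigma_k(x_a)=0 .
\end{equation}
Here $QH_k^\sigma(x_a)=\sum_i\phi_i(x_a)\sigma(H_i)$ if $QH_k(z)=\sum_i\phi_i(z)H_i$.
\item $\sigma$ preserves the order of operators. When $\chi(\cE)=1$, the map it induces on symbols is the spectral transformation.
\end{enumerate}
\end{Th}

The other degrees are reduced to $\chi(\cE)=1$ in Lemma \ref{generic}. No completions are needed. The proof has three parts.
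\begin{itemize}
\item Section \ref{s-man}: the Lax matrix on a curve is a Manin matrix, and the entries of its last column are commuting vector fields.
\item Section \ref{s-four}: removing line subbundles one at a time gives $n-1$ Fourier transforms. Their product is $\sigma$, and it can be written as a formal oscillating integral.
\item Section \ref{s-sep}: the entries of the last column are derivatives in the variables of this integral and in $x_a$. So the Laplace expansion of $\cQ$ is a total derivative, and integration by parts gives (\ref{sep}).
\end{itemize}

\paragraph{Applications.} In Section \ref{s-cramer} the Hitchin Hamiltonians are expressed in the separated variables as ratios of two determinants. Section \ref{s-gaudin} spells out the Gaudin case.

\paragraph{Remarks.}
1) For $n=2$ the Gaudin model was separated by Sklyanin \cite{Sk89}. Genus one is treated in \cite{EFR96}, and higher genus, by path integrals, in \cite{HS07}. Separated variables for the $sl_3$ Gaudin model were obtained by Ribault \cite{Ri09}. For spin chains of higher rank see \cite{Sm01,MN18,RV19}.

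\noindent 2) The diagram of Section \ref{s-four} is the one used by Drinfeld \cite{Dr83} and Laumon \cite{La87} to construct automorphic sheaves, with flags added. The idea that it underlies Sklyanin's variables is due to Frenkel \cite{Fr95}, who worked out the case of $sl_2$ in genus zero. Proposition \ref{div} below is a form of the oper equation for Hecke operators \cite{BD,EFK21}. We prove it directly, because we need it on a specified affine open set.

\noindent 3) The theorem is algebraic and birational. It does not solve the spectral problem in a Hilbert space, and we do not treat the Yangian conjecture of \cite{CF07}.

\section{Lax matrices on a curve as Manin matrices. Definitions and elementary properties}\label{s-man}

\subsection{Twists}
By a {\em twist} we mean a sheaf of twisted differential operators. Twists can be pulled back, multiplied and raised to complex powers, and we write them as if they were line bundles. A {\em lift} of a vector field to a twist is a first order operator with this field as its symbol. Two lifts differ by a function.

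The trivializations of the graded pieces of the flag form a torsor over $\cB$ under the commutative group $(\mathcal O_\Sigma^*)^n$. Choose a linear form $\lambda$ on its Lie algebra which vanishes on $(1,\dots,1)$. It defines a twist $\cL_\lambda$. For reduced $\Sigma$ this is a product of complex powers of the graded pieces. Put
\[
\cL=\det R\Gamma(X,\End\cE)^{1/2}\otimes\cL_\lambda .
\]
Scalar automorphisms act on $\cL$ with weight zero, so it descends to $B$. The skew field $\DD$ is generated by the $\cL$-twisted differential operators at the generic point of $B$.

\subsection{Talalaev's formula}\label{s-tal}
Fix a point $\infty\notin X^\circ\cup\Sigma$, shrinking $X^\circ$ if necessary. A {\em frame} of $\cE$ at $x\in X^\circ$ is a basis of $\cE$ on the formal disc at $x$. Flagged bundles with a point $x$ and a frame form a $GL_n[[t]]$-torsor $\widehat\cB$ over $\cB\times X^\circ$, where $t=z-z(x)$.

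Let $\mathfrak a$ be the Lie algebra spanned by the scalars, by $gl_n((t))$ and by an element $\tau$. With $E_{ij}[r]=E_{ij}t^r$, its relations are
\begin{align*}
[E_{ij}[r],E_{kl}[s]]&=\delta_{jk}E_{il}[r+s]-\delta_{il}E_{kj}[r+s]-r\delta_{r,-s}(n\delta_{il}\delta_{jk}-\delta_{ij}\delta_{kl}),\\
[\tau,E_{ij}[r]]&=-rE_{ij}[r-1].
\end{align*}
We use two known facts.

\medskip\noindent{\bf Fact 1} (\cite{BD}, \cite{FB04}). An element $\xi\in gl_n((t))$ acts on $\widehat\cB$ by multiplying the frame on the right by $1+\varepsilon\xi$ and regluing the bundle. The element $\tau$ moves $x$, keeping the bundle, and the frame as a function of $z$, fixed. These vector fields lift to a $GL_n[[t]]$-equivariant action of $\mathfrak a$ on the pull-back of $\cL$. For frames at distinct points the actions commute.

\medskip
Let $\cU$ be the quotient of the enveloping algebra of $\mathfrak a$, with the scalars identified, by the left ideal generated by $gl_n[[t]]$. It has a PBW filtration, and $\gr\cU$ is the polynomial ring in $\tau$ and the $E_{ij}[r]$, $r<0$.

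\medskip\noindent{\bf Fact 2} (\cite{CF07}, \cite{CT06}, \cite{CM09}). The matrix $M_{ij}=\delta_{ij}\tau+E_{ij}[-1]$ is a Manin matrix, that is, $[M_{ij},M_{kl}]=[M_{kj},M_{il}]$. Its column determinant $\cdet M\in\cU$ is $GL_n[[t]]$-invariant.

\medskip
An element of $\cU$ sends a twisted function on $B\times X^\circ$ to one on $\widehat\cB$. An invariant element therefore gives a differential operator on $B\times X^\circ$, and $\tau$ gives $\partial_z$.

\begin{Def}
The {\em quantum spectral curve} $\cQ$ is the operator given by $\cdet M$.
\end{Def}

\begin{Ex}\label{ex}\rm
Let $X=\mathbb P^1$ and $\Sigma=z_1+\dots+z_N$, with $N\ge3$ distinct finite points. In degree zero, $B$ is the generic part of the quotient of a product of $N$ flag varieties by $GL_n$. Regluing the trivial bundle by a loop $\gamma$ that is regular outside $x$ amounts to moving the $p$-th flag by $\gamma(z_p)^{-1}$. So $E_{ij}[-1]$ acts as $\sum_pe^{(p)}_{ij}/(z_p-x)$, where $e^{(p)}_{ij}$ is the action of $gl_n$ on the $p$-th factor. Hence
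\[
\cQ=\cdet(\partial_z-L(z)),\qquad L_{ij}(z)=\sum_{p=1}^N\frac{e_{ij}^{(p)}}{z-z_p},
\]
which is Talalaev's operator for the Gaudin model.
\end{Ex}

\subsection{Elementary properties}
Denote the entries of the last column of $M$ by
\[
m_i=E_{in}[-1]\quad(i<n),\qquad m_n=\tau+E_{nn}[-1].
\]

\begin{Lem}\label{laplace}
The $m_i$ commute, and $\cdet M=\sum_im_i\Delta_i$ for some $\Delta_i\in\cU$.
\end{Lem}
\PRF The Manin relation with $j=l$ says that the entries of a column commute. The relation with $j\ne l$ shows that in the expansion of $\cdet M$ the factors from two adjacent columns may be interchanged. So we can write the factors from the last column first. The $\Delta_i$ are then the cofactors. \BX

\begin{Lem}\label{generic}
(a) It suffices to prove Theorem \ref{main} when $\chi(\cE)=1$.

(b) A generic flagged bundle of any rank and degree has only scalar automorphisms. If its Euler characteristic is nonnegative, then its $H^1$ vanishes.
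\end{Lem}
\PRF (a) Tensoring with $\mathcal O(\infty)$ raises $\chi$ by $n$ and preserves $\cL$ and $\cQ$.

Let $p$ be a point of multiplicity one in $\Sigma$. Replace $\cE$ by the sheaf of sections whose value at $p$ lies in the hyperplane of the flag. This is an isomorphism of stacks which lowers the degree by one. It permutes the graded pieces at $p$ cyclically, and multiplies $\det R\Gamma(\End\cE)$ by powers of these lines. So it carries $\cL$ to a twist of the same form. Since it takes place at $p$, it commutes with the action of $\mathfrak a$ and preserves $\cQ$.

(b) The stack is irreducible and both conditions are open, so one example of each is enough. For $g\ge2$ take a stable bundle. Otherwise the modifications at $p$ let us choose the degree. For $g=1$ make it prime to the rank and take a stable bundle. For $g=0$ take the trivial bundle. Two generic flags are preserved only by a maximal torus. Since $\deg\Sigma\ge3$, there is also either a third flag or a first order deformation of one of the two, and generically this leaves only the scalars.

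Finally, a sum of generic line bundles with $\chi\ge0$ has $H^1=0$. \BX

From now on $\chi(\cE)=1$.

\section{The chain of Fourier transforms}\label{s-four}

\subsection{The Drinfeld--Laumon diagram}
Put $L_j=\Omega^{1-j}$ for $j=1,\dots,n$. Let $\cB_j$ be the stack of flagged bundles of rank $n-j+1$ and degree $\deg\cE-\sum_{i<j}\deg L_i$, and let $B_j$ be the variety of its generic objects. Thus $\cB_1=\cB$.

\begin{Def}
$\cM_j$ is the stack of pairs $(\cF,s)$, where $\cF\in\cB_j$ and $s:L_j\to\cF$ is nonzero. For $j<n$ we require that $s$ vanish nowhere, and that over $\Sigma$ its image be complementary to the hyperplane of the flag.
\end{Def}

For $j=n$ the pair is a divisor of degree $d$, so $\cM_n=\operatorname{Sym}^dX$.

For $j<n$ the quotient $\cF'=\cF/L_j$ inherits a flag, and the hyperplane splits the extension over $\Sigma$. These data determine the pair. Hence $\cM_j\to\cB_{j+1}$ is smooth, its fibres are the stacks of extensions of $\cF'$ by $L_j(-\Sigma)$, and $\cM_j$ is irreducible. Serre duality gives
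\begin{equation}\label{serre}
\Ext^1(\cF',L_j(-\Sigma))=\Hom(L_{j+1},\cF')^* .
\end{equation}
The numbers $r_j=\chi(\cF\otimes L_j^{-1})$, $\cF\in\cB_j$, satisfy
\[
r_1=1,\qquad r_{j+1}=r_j+g-1+(n-j)\deg\Omega .
\]
Since $d>0$, we get $r_j\ge2$ for $j\ge2$.

\begin{Lem}\label{bir}
$\cM_j$ is birational to the vector bundle with fibre $\Hom(L_j,\cF)$ over the generic part of $\cB_j$. For $j<n$ it is also birational to the vector bundle with fibre (\ref{serre}) over the generic part of $\cB_{j+1}$. In particular, $\cM_j$ is generically a variety, and $\cM_1$ is birational to $B$.
\end{Lem}
\PRF For generic $\cF'$ we have $\Hom(\cF',L_j(-\Sigma))=0$, by duality and Lemma \ref{generic}(b). This gives the second statement.

For the first we must check that a generic map $L_j\to\cF$ to a generic bundle of rank $k\ge2$ vanishes nowhere. Transversality to generic flags is then automatic. Forget the flags. The pairs with $H^1(\cF\otimes L_j^{-1})=0$ form a stack of dimension $\dim\operatorname{Bun}_k+r_j$. The pairs in which $s$ vanishes on a divisor $D$ of degree $m$ are extensions of a bundle $\cF''$ by $L_j(D)$. They form a stack of dimension
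\[
m+\dim\operatorname{Bun}_{k-1}-\chi(\cF''^{\,*}\otimes L_j(D))=\dim\operatorname{Bun}_k+r_j-(k-1)m ,
\]
by Riemann--Roch. So $m=0$ generically.

The last statement follows from Lemma \ref{generic}(b) and $r_1=1$. \BX

Call a twist on $\cB_j$ {\em tautological} if it is a product of a twist defined by the graded pieces of the flag and of complex powers of lines $\det R\Gamma(\mathcal G)$. Here $\mathcal G$ is $\End\cF$, or the tensor product of $\cF$ or $\cF^*$ with a fixed line bundle.

On $\cM_j$, $j<n$, we have the exact sequence $0\to L_j\to\cF\to\cF'\to0$. It identifies the pull-back of a tautological twist on $\cB_j$ with the pull-back of a tautological twist on $\cB_{j+1}$. The relative canonical bundle of $\cM_j\to\cB_{j+1}$ is the pull-back of
\[
\omega_j=\det R\Gamma(\cF'^{\,*}\otimes L_j(-\Sigma)),
\]
which is tautological too. Starting from $\cL_1=\cL$, we obtain tautological twists $\cL_j$ on $\cB_j$ and isomorphisms
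\begin{equation}\label{step}
\cL_j\cong\cL_{j+1}\otimes\omega_j\qquad\text{on all of }\cM_j .
\end{equation}
Let $\DD_j$ be the skew field generated by the $\cL_j$-twisted differential operators at the generic point of $\cM_j$. Then $\DD_1=\DD$.

\subsection{One Fourier transform}
Replace each $\cM_j$ by a small affine open subset $\cM_j^\circ$, and put $Z_j=\cM_j^\circ\times_{\cB_{j+1}}\cM^\circ_{j+1}$. A point of $Z_j$ is a generic $\cF'$ with vectors $e$ and $s$ in the two dual spaces of (\ref{serre}), modulo the scalar automorphisms of $\cF'$. So $Z_j$ is an affine variety carrying the function $f_j=\langle e,s\rangle$.

By (\ref{step}), $\cL_j$-twisted functions on $Z_j$ are $\cL_{j+1}$-twisted top forms along the fibres of $Z_j\to\cM^\circ_{j+1}$. As usual, $e^{f}$ denotes a formal generator on which a vector field $\xi$ acts as multiplication by $\xi(f)$.

\begin{Prop}\label{four}
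There is an order preserving isomorphism $\sigma_j:\DD_j\to\DD_{j+1}$ with the following property. Let $N$ be a left $\DD_j$-vector space, regarded as a $\DD_{j+1}$-space through $\sigma_j$, and let $N_{Z_j}$ be its pull-back to $Z_j$. Then there is a map
\[
I_j:\Gamma(Z_j,e^{f_j}N_{Z_j})\to N,\qquad I_j(e^{f_j}\nu)=\nu\quad(\nu\in N),
\]
which vanishes on the forms exact along the fibres, and commutes with the twisted differential operators on $\cM^\circ_{j+1}$.
\end{Prop}
\PRF Let $F$ be the function field of $B_{j+1}$. The formulas below do not depend on a choice of universal bundle or of bases, because the factor $\omega_j$ accounts for the volume form $de$. So we may pass to a finite Galois extension of $F$ over which a universal bundle exists, and descend at the end.

Let $e_1,\dots,e_r$ and $s_1,\dots,s_r$ be dual coordinates, where $r=r_{j+1}\ge2$. Let $A$ be the algebra generated by the twisted differential operators of $F$, the $e_i$ and the $\partial_i=\partial/\partial e_i$. Grade it by $\deg e_i=1$, $\deg\partial_i=-1$. Twisted functions on $\cM_j$ are functions of $e$ that are homogeneous of a certain degree $c\in\CC$. They are acted on by
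\[
A_c=A^0\big/\big(\textstyle\sum_ie_i\partial_i-c\big).
\]
Since $r\ge2$, the ring $\gr A_c$ is a Noetherian domain whose field of fractions consists of the rational functions on $T^*\cM_j$. Thus $A_c$ is an Ore domain contained in $\DD_j$. It generates $\DD_j$, because $e_i/e_k=(e_i\partial_1)(e_k\partial_1)^{-1}$. So $\DD_j$ is its skew field of fractions.

The substitution $\partial_i=-s_i$, $e_i=\partial/\partial s_i$ preserves the order on $A^0$. It turns $A_c$ into the corresponding algebra for $\cM_{j+1}$, with degree $-c-r$. This defines $\sigma_j$.

Put $N_m=e_1^mN$, which plays the role of the functions of degree $c+m$. Then $\bigoplus_{m\in\mathbb Z}N_m$ is an $A$-module. A nonzero homogeneous polynomial $P(\partial)$ of degree $k$ maps $N_m$ bijectively to $N_{m-k}$, because $e_1^{k-m}P(\partial)e_1^m$ is a nonzero element of $\DD_j$. So homogeneous rational functions of $\partial$ act on this module.

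A section on $Z_j$ is a finite sum of terms $h(s)\,\nu\,e^{\langle e,s\rangle}$, where $h$ is a homogeneous rational function of some degree $m$ and $\nu\in N_m$. Define
\[
I_j\big(h(s)\,\nu\,e^{\langle e,s\rangle}\big)=h(-\partial)\,\nu .
\]
A derivative in $e_i$ is sent to $h(-\partial)(\partial_i-\partial_i)\nu=0$. A derivative in $s_i$ is sent to
\[
\frac{\partial h}{\partial s_i}(-\partial)\,\nu+h(-\partial)e_i\nu=e_i\,h(-\partial)\nu .
\]
Functions of $s$ and derivations of $F$ clearly commute with $I_j$. \BX

\subsection{The product of the transforms}
Let $C\subset(X^\circ)^d$ be the affine variety of $d$ distinct ordered points. Put
\[
\cW=\cM_1\times_{\cB_2}\cM_2\times_{\cB_3}\dots\times_{\cB_n}C ,
\]
where $C$ maps to $\cB_n$ through $\cM_n$. A point of $\cW$ is a flagged bundle $\cE$ with subbundles $0=\cE_0\subset\cE_1\subset\dots\subset\cE_n=\cE$, transversal to the flag over $\Sigma$, and with identifications
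\[
\cE_j/\cE_{j-1}=L_j\quad(j<n),\qquad\cE/\cE_{n-1}=L_n(x_1+\dots+x_d).
\]
Put $f=\sum_jf_j$. The isomorphisms (\ref{step}) give
\begin{equation}\label{total}
\cL\cong\cL_n\otimes K_{\cW/C}\qquad\text{on all of }\cW .
\end{equation}
Let $W^\circ\subset\cW$ be the open set lying over all the $\cM_j^\circ$. It is an affine variety. We may take $\cM_n^\circ$ inside the image of $C$.

Let $\EE'=\CC(C)\otimes_{\CC(\cM_n)}\DD_n$. This is the skew field of $\cL_n$-twisted operators on $C$, and $\DD_n=(\EE')^{\Sd}$. Put
\[
\sigma=\sigma_{n-1}\cdots\sigma_1:\DD\to(\EE')^{\Sd}.
\]
Top de Rham cohomology along a composite of smooth affine maps is computed in stages. So the maps $I_j$, for $N=\DD$, can be composed, and we get the following.

\begin{Cor}\label{int}
There is a map $I:\Gamma(W^\circ,e^f\DD_{W^\circ})\to\EE'$, linear over $\mathcal O(C)$, with $I(e^fH)=\sigma(H)$ for $H\in\DD$. Let $y$ be a lift to $\cL_n$ of a vector field on $C$, and let $\xi$ be a vector field on $W^\circ$ projecting to that field. Then
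\[
I(\xi^\sharp\omega)=y\,I(\omega),
\]
where $\xi^\sharp$ is the Lie derivative defined by (\ref{total}) and $y$. In particular, $I(\xi^\sharp\omega)=0$ for vertical $\xi$ and $y=0$.
\end{Cor}

\section{Quantum separation of variables}\label{s-sep}

\subsection{The last column as a set of derivatives}\label{s-coord}
Let $\cW_0$ be defined like $\cW$, but with no points $x_a$, so that the last quotient is $L_n$. The preimage $\cE^0\subset\cE$ of $L_n\subset L_n(\sum_ax_a)$ defines a smooth representable map $\pi:\cW\to\cW_0$. The value of $f_j$ is the class in $H^1(X,K_X)$ of the extension $\cE^0_{j+1}/\cE^0_{j-1}$. Hence $f$ is constant on the fibres of $\pi$.

We introduce coordinates. For each $i<j$ choose a finite dimensional space of Laurent polynomials at $\infty$ which maps onto $H^1(L_j^{-1}\otimes L_i(-\Sigma))$. Reglue $\bigoplus_jL_j$ at $\infty$ by the unitriangular matrices with entries in these spaces. This gives a map $Y\to\cW_0$ from an affine space, which is smooth and surjective by induction on $j-i$.

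Over $X^\circ$ the bundle $\cE^0$ now has the basis $v_j=dz^{1-j}$, and $\cE$ has at $x_a$ a unique frame of the form
\begin{equation}\label{frame}
v_1,\ \dots,\ v_{n-1},\ \frac{v_n+\sum_{i<n}u_{i,a}v_i}{z-z(x_a)},\qquad u_{i,a}\in\CC .
\end{equation}
Therefore
\[
\widetilde W:=\cW\times_{\cW_0}Y=Y\times C\times\CC^{(n-1)d}.
\]
Put $\partial_{i,a}=\partial/\partial u_{i,a}$ for $i<n$, and $\partial_{n,a}=\partial/\partial z(x_a)$. These vector fields have two lifts to $\cL$.

{\em The first lift.} The frame (\ref{frame}) is the basis $(v_j)$ multiplied by the matrix
\[
\gamma=\Big(1+\sum_{i<n}u_{i,a}E_{in}\Big)\operatorname{diag}(1,\dots,1,t^{-1}),\qquad t=z-z(x_a).
\]
We have $\gamma^{-1}\partial_{i,a}\gamma=E_{in}t^{-1}$ for all $i\le n$, and $\partial_{n,a}$ also moves the point $x_a$. So the map $\widetilde W\to\widehat\cB$ given by the frame at $x_a$ carries $\partial_{i,a}$ to the vector field $m_i$. Fact 1 then provides a lift $m_{i,a}$ of $\partial_{i,a}$. The frames at the other points are constant along $\partial_{i,a}$. Hence all the $m_{i,a}$ commute, by Lemma \ref{laplace} and Fact 1.

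{\em The second lift.} Trivialize $K_C$ by the forms $dz(x_a)$. Then (\ref{total}) becomes
\[
\cL\cong(\cL_n\otimes\pi^*K_{\cW_0})\otimes K_{\cW/\cW_0}.
\]
Choose lifts $y_a$ of the fields $\partial/\partial z(x_a)$ to $\cL_n$. They give the first factor a connection along the fibres of $\pi$. So a vector field $\xi$ along these fibres acts on $\cL$ by a Lie derivative $\xi^\sharp$, and $(h\xi)^\sharp=\xi^\sharp\circ h$ for every function $h$. This construction commutes with the base change $Y\to\cW_0$. On $W^\circ$, for $\xi$ projecting to $0$ or to $\partial/\partial z(x_a)$, it gives the Lie derivative of Corollary \ref{int}.

\begin{Lem}\label{lifts}
There is a unique choice of the $y_a$ for which $m_{i,a}=\partial_{i,a}^\sharp$ for all $i$ and $a$. These $y_a$ commute, and $\Sd$ permutes them.
\end{Lem}
\PRF Start from any choice. The difference $c_{i,a}=m_{i,a}-\partial^\sharp_{i,a}$ is a regular function on $\widetilde W$.

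The torus $(\CC^*)^n$ acts on $\cW$ by rescaling the identifications of the successive quotients. This does not change $\cE$ or the $x_a$. It multiplies the isomorphisms of determinant lines and torsors behind (\ref{step}) by constants, so it preserves the isomorphism of twists (\ref{total}). The action lifts to $\widetilde W$, where it rescales the $v_j$ and multiplies the frames by constant diagonal matrices. Thus both lifts are equivariant, and $c_{i,a}$ has the same weight as $\partial_{i,a}$.

The coordinates on $Y$ and the $u_{i,a}$ are entries of matrices lying strictly above the diagonal. So they all have positive weight for a suitable one-parameter subgroup. For $i<n$ the function $c_{i,a}$ then has negative weight, and must vanish. The function $c_{n,a}$ has weight zero, so it is a function on $C$, and we absorb it into $y_a$.

The resulting choice is unique, hence $\Sd$-equivariant. Finally,
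\[
[y_a,y_b]=[\partial^\sharp_{n,a},\partial^\sharp_{n,b}]=[m_{n,a},m_{n,b}]=0 .
\]
\BX

The skew field $\EE'$ is generated by $\CC(C)$ and these commuting $y_a$. This identifies $\EE'$ with $\EE$, compatibly with $\Sd$ and with the order. We have thus constructed the isomorphism $\sigma:\DD\to\EE^{\Sd}$.

\subsection{The Laplace expansion as a total derivative}
On $\widetilde W$, Lemma \ref{laplace} will show at once that $\cQ$ is a total derivative. But $I$ is defined on $W^\circ$, where the coordinates $u_{i,a}$ do not exist. So we need a descent argument.

Let $\cT$ be the rank $n$ bundle on $\cW$ of those vectors along the fibres of $\pi$ which change only the point $x_1$ and the modification of $\cE^0$ at it. On $\widetilde W$ it has the basis $\partial_{1,1},\dots,\partial_{n,1}$. Let $\cV$ be the bundle on $\cW$ associated with $\cU$ and with the frames at $x_1$. A section $v$ of $\cV$ sends a twisted function $\Psi$ on $B\times X^\circ$ to a twisted function $v\Psi$ on $W^\circ$, where we use the map $(\cE,x_1):W^\circ\to B\times X^\circ$. By Fact 2, $\cdet M$ is a section of $\cV$, and it sends $\Psi$ to the pull-back of $\cQ\Psi$.

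Let $\xi$ be a section of $\cT$, and choose a family of frames at $x_1$. Along $\xi$ the bundle does not change outside $x_1$. So the derivative of the frame along $\xi$ is an element of $gl_n((t))\oplus\CC\tau$ with function coefficients. The lift $\xi^\sharp$ fixes a scalar term, and we get an element $\hat\xi$ of $\mathfrak a$ with function coefficients. Write a section $v$ of $\cV$ in this frame as a $\cU$-valued function, and put
\[
\nabla_\xi v=\xi(v)+\hat\xi\,v .
\]
This does not depend on the frame, and
\begin{equation}\label{nabla}
(\nabla_\xi v)\Psi=\xi^\sharp(v\Psi),\qquad\nabla_{h\xi}\,v=\nabla_\xi(hv).
\end{equation}
Call a finite sum of terms $\nabla_\xi v$ a {\em divergence}.

\begin{Prop}\label{div}
The section $\cdet M$ is a divergence on $W^\circ$.
\end{Prop}
\PRF {\em Step 1: on $\widetilde W$.} Let $\widetilde F$ be the function field of $\widetilde W$. Use the frame (\ref{frame}), so that the rational sections of $\cV$ form $\widetilde F\otimes\cU$. By Lemma \ref{lifts}, the operator $\nabla$ along $\partial_{i,1}$ is
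\[
\delta_i=\partial_{i,1}\otimes1+1\otimes m_i .
\]
By (\ref{nabla}) the divergences form the space $\sum_i\delta_i(\widetilde F\otimes\cU)$. The cofactors $\Delta_i$ are constant, so Lemma \ref{laplace} gives $\cdet M=\sum_i\delta_i\Delta_i$. Thus $\cdet M$ is a divergence here.

Take $m_1,\dots,m_n$ as the first of a set of polynomial generators of $\gr\cU$. Let $\cU'\subset\cU$ be the span of the ordered monomials in the other generators. The $\delta_i$ commute and have the symbols $m_i$. Hence, by the PBW theorem,
\[
\widetilde F\otimes\cU=\bigoplus_{\alpha\in\mathbb Z_{\ge0}^n}\delta^\alpha(\widetilde F\otimes\cU'),
\]
compatibly with the filtration. The divergences are the sum of the terms with $\alpha\ne0$. So {\em the symbol of a nonzero divergence lies in the ideal $(m_1,\dots,m_n)$.}

{\em Step 2: frames on $W^\circ$.} Call a frame at $x_1$ {\em adapted} if its $j$-th vector lies in $\cE_j$ and has the same image in $\cE_j/\cE_{j-1}$ as the $j$-th vector of (\ref{frame}). Adapted frames form a torsor under the pro-unipotent group of unitriangular matrices over $\CC[[t]]$. Since $W^\circ$ is affine, we can choose one over all of $W^\circ$.

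Modulo $gl_n[[t]]$ and the scalars, this group preserves the span of $m_1,\dots,m_n$ and acts on it unitriangularly. So the conclusion of Step 1 holds in the chosen frame as well. Moreover, $\cT$ has a basis $\xi_1,\dots,\xi_n$ on $W^\circ$ with $\hat\xi_i\equiv m_i$ modulo $gl_n[[t]]$ and the scalars. The operator $\nabla_{\xi_i}$ raises the PBW degree by one, and acts on symbols as multiplication by $m_i$.

{\em Step 3: descent.} Among the differences between $\cdet M$ and a divergence on $W^\circ$, choose one, $v$, of minimal PBW degree. Suppose that $v\ne0$. Its pull-back to $\widetilde W$ is a nonzero divergence, so its symbol lies in $(m_1,\dots,m_n)$. This ideal is generated by some of the polynomial variables. Hence the symbol equals $\sum_im_i\gr v_i$, with $v_i\in\mathcal O(W^\circ)\otimes\cU$. Then $v-\sum_i\nabla_{\xi_i}v_i$ has smaller degree, a contradiction. \BX

\subsection{The separated equation}
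We prove part 1 of Theorem \ref{main}. By symmetry it is enough to take $a=1$.

Let $\mu$ be an indeterminate. Consider the module $\DD\otimes\mathcal O(X^\circ)[\mu]\,e^{\mu z}$ over the twisted operators on $\cM_1^\circ\times X^\circ$, and its element $\Psi=1\otimes e^{\mu z}$. We have
\[
\cQ\Psi=\sum_kQH_k(z)\,\mu^ke^{\mu z}.
\]
By Proposition \ref{div} and (\ref{nabla}), the pull-back of $\cQ\Psi$ to $W^\circ$ equals $\sum_i\xi_i^\sharp(v_i\Psi)$ for some sections $v_i$ of $\cV$. Here $\xi_1,\dots,\xi_{n-1}$ are vertical over $C$, and $\xi_n$ projects to $\partial/\partial z(x_1)$. All of them annihilate $f$, so they commute with multiplication by $e^f$.

Multiply by $e^f$, remove the factor $e^{\mu z(x_1)}$, and apply $I$. By Corollary \ref{int} the terms with $i<n$ vanish, and we get
\[
\sum_kQH^\sigma_k(x_1)\,\mu^k=(y_1+\mu)\,b(\mu)
\]
for some $b(\mu)\in\EE[\mu]$. The linear map $b\,\mu^k\mapsto(-y_1)^kb$, $b\in\EE$, annihilates the right hand side. It sends the left hand side to the left hand side of (\ref{sep}). \BX

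\subsection{The classical limit}
We prove part 2. Each $\sigma_j$ preserves the order. The substitution defining it shows that covectors $\eta_j$ on $\cM_j$ and $\eta_{j+1}$ on $\cM_{j+1}$ correspond exactly when $\eta_j+df_j=\eta_{j+1}$ at a point of $Z_j$.

A covector on $B$ is a Higgs field $\varphi\in H^0(\End\cE\otimes\Omega)$, strictly compatible with the flag. We normalize Serre duality so that the symbol of $E_{ij}[-1]$ is $\varphi_{ji}(x)$. Composing the correspondences, a generic $\varphi$ goes to the covector $\eta$ on $C$ for which
\[
\varphi+df=\eta\qquad\text{at a point of }W^\circ .
\]

The vertical tangent space of $\cW\to C$ is $H^1(\mathfrak n(-\Sigma))$, where $\mathfrak n$ consists of the endomorphisms mapping each $\cE_j$ to $\cE_{j-1}$. By Serre duality, $\varphi+df$ vanishes on it exactly when two conditions hold. First, $\varphi(\cE_j)\subset\cE_{j+1}\otimes\Omega$. Second, the induced maps $L_j\to(\cE_{j+1}/\cE_j)\otimes\Omega$ are, up to sign, the identity for $j<n-1$ and the inclusion $L_{n-1}\subset L_{n-1}(\sum_ax_a)$ for $j=n-1$.

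So for $j<n$ the subbundle $\cE_j$ is spanned by $s,\varphi s,\dots,\varphi^{j-1}s$, where $s$ spans $\cE_1$. The $x_a$ are the zeros of $s\wedge\dots\wedge\varphi^{n-1}s$. Now evaluate on $\partial_{n,a}$. The form $df$ gives zero, so the symbol of $y_a$ is the entry $\varphi_{nn}(x_a)$ in the frame (\ref{frame}). This is the eigenvalue of $\varphi(x_a)$ on $\cE/\cE_{n-1}$. We have recovered the spectral transformation, and Theorem \ref{main} is proved. \BX

\section{Applications}

\subsection{Cramer's formula for the Hitchin Hamiltonians}\label{s-cramer}
Suppose that $\Sigma=0$, or that we are in the setting of Example \ref{ex}. In these cases $\cQ$ is known to be the universal oper, with prescribed exponents at the marked points \cite{BD,FFR94,CT06}. Such opers form an affine space of dimension $d$. So we can write
\[
\sum_k(-\partial_z)^k\circ QH_k(z)=P_0+\sum_{\alpha=1}^dP_\alpha H_\alpha .
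\]
Here $P_0,\dots,P_d$ are linearly independent scalar differential operators on $X^\circ$, and $H_1,\dots,H_d$ generate the algebra of Hamiltonians.

Let $\Theta$ be the $d\times d$ matrix with entries $\Theta_{a\alpha}=P_\alpha(x_a,y_a)$. Entries from different rows commute, so it is a Manin matrix. Put $\theta=\det\Theta$, and let $\theta_\alpha$ be the determinant obtained when $P_\alpha$ is replaced by $P_0$.

\begin{Cor}
We have $\theta\ne0$ and
\[
\sigma(H_\alpha)=-\theta^{-1}\theta_\alpha .
\]
If $h_\alpha\in\CC$ and $(P_0+\sum_\alpha h_\alpha P_\alpha)\,q=0$, then $\psi=q(x_1)\cdots q(x_d)$ satisfies $(\theta_\alpha+h_\alpha\theta)\psi=0$ for all $\alpha$.
\end{Cor}
\PRF After a linear change of $P_1,\dots,P_d$, their leading symbols are linearly independent functions on $T^*X^\circ$. The determinant formed from these symbols is then nonzero, and it is the symbol of $\theta$.

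Equation (\ref{sep}) reads $\sum_\alpha\Theta_{a\alpha}\sigma(H_\alpha)=-P_0(x_a,y_a)$. Multiply it on the left by the adjugate matrix of $\Theta$, and use Cramer's rule $\Theta^{adj}\Theta=\theta\cdot\mathrm{Id}$ for Manin matrices \cite{CF07}. The statement about $\psi$ follows in the same way. \BX

It was shown in \cite{ER03,BT02} that ratios of this form commute. The corollary identifies these commuting families with the quantum Hitchin systems of Beilinson and Drinfeld.

\subsection{The Gaudin case}\label{s-gaudin}
In the setting of Example \ref{ex} we have $d=\frac12Nn(n-1)-(n^2-1)$, and the $x_a$ may be identified with their coordinates. Write $\cdet(\partial_z-L(z))=\sum_kQH_k(z)\partial_z^k$, and identify $\DD$ with its image under $\sigma$. Theorem \ref{main} then gives, for the Gaudin model, the commutativity, the canonical relations, the characteristic equation and the generation property that \cite{CF07} requires of separated variables.

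\begin{Cor}
For all $n\ge2$ and $N\ge3$ with $d>0$, there is a monic polynomial $\mathsf B(z)\in\DD[z]$ of degree $d$ with $[\mathsf B(z),\mathsf B(w)]=0$. Adjoining its roots $x_1,\dots,x_d$ to $\DD$ gives a skew field containing elements $y_1,\dots,y_d$ such that
\[
[x_a,x_b]=[y_a,y_b]=0,\qquad[y_a,x_b]=\delta_{ab},\qquad\sum_k(-y_a)^kQH_k(x_a)=0 .
\]
In the last equation $x_a$ is substituted on the left of the operator coefficients. Every element of $\DD$ is a symmetric rational expression in the pairs $(x_a,y_a)$.
\end{Cor}
\PRF Take $\mathsf B(z)=\prod_a(z-x_a)$. Its coefficients lie in $\EE^{\Sd}=\DD$, and together with $\DD$ its roots generate $\EE$. The rest is Theorem \ref{main}. \BX

\section{Concluding remarks and open problems}

Over a local field, each step of Section \ref{s-four} has an analytic counterpart, namely an ordinary Fourier transform followed by a change of twist. It would be valuable to deduce from this that the product functions attached to real opers form a basis of the Hilbert space, as the analytic Langlands correspondence \cite{EFK21} suggests. This needs estimates which are not given here.

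The isomorphism $\sigma$ exists at every level, since Section \ref{s-four} uses only that the twist is tautological. The critical level enters through the invariance of $\cdet M$. Away from it one may expect the null vector equations of the $W_n$-algebra to take the place of (\ref{sep}); compare \cite{HS07,Ri09}. Partial flags, and a difference analogue of the chain for Yangians, also remain to be treated.

For other simple groups the classical Hitchin fibres are Prym varieties rather than Jacobians. There the right formulation of the problem is itself open.

\end{document}
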